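\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bt}{\mathbf{t}}

\begin{document}

\title[Boundary of the Macdonald-Koornwinder Graph]
{Boundary of the Branching Graph of the Macdonald-Koornwinder Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the boundary of the branching graph of the six-parameter Macdonald-Koornwinder polynomials, provided that the four Askey-Wilson parameters are neither all positive nor all negative. This yields a $(q,t)$-analog of the Edrei-Voiculescu theorem with hyperoctahedral symmetry.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
A positive branching formula attaches probability weights to Gelfand-Tsetlin patterns, and the basic problem is then to find all Gibbs measures for these weights, i.e.\ the boundary of the branching graph. For the Schur polynomials the answer is the Edrei-Voiculescu theorem \cite{edr,voi,ver-ker}. It was extended to the symplectic and orthogonal characters by Boyer \cite{boy}, and to the Jack polynomials and the $BC$-type Jacobi polynomials by Okounkov and Olshanski \cite{oko-ols:jack,oko-ols:bc}. At the $(q,t)$-level, Matveev \cite{mat} proved Kerov's conjecture on the positive specializations of the Macdonald polynomials, which underlie the Macdonald processes of \cite{bor-cor} (see \cite{gor} for the associated law of large numbers). Graphs with weights in geometric progression were treated in \cite{cue,ols:extended} for the Macdonald polynomials and in \cite{cue-gor} for the classical characters.

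For the Macdonald-Koornwinder polynomials \cite{koo} the problem has, to our knowledge, remained open. Their branching polynomials factorize into two steps at one special point \cite[Sec.~5]{rai}, and were computed in general by van Diejen and Emsiz \cite{die-ems} (cf.\ \cite{nte} for the degeneration $t=0$). The general formula is an alternating sum, however. Moreover, the method of \cite{oko-ols:bc} rests on a binomial formula at the base point of the graph, which is not available here.

Our purpose is to determine the boundary in question. Three tools are used: a resummation of the formula of \cite{die-ems} into positive terms, with bounds that are uniform in the number of variables; a comparison with the Macdonald polynomials in large rank; and Matveev's theorem. The passage from extremality to multiplicativity follows the pattern of the Kerov-Vershik ring theorem. The last step adapts Szeg\H{o}'s asymptotics of Toeplitz minors in the form given by Bump and Diaconis \cite{bum-dia}.

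Section \ref{sec2} collects the known formulas that we need, and Section \ref{sec3} states the results. The bounds for the branching polynomials are established in Section \ref{sec4} and the boundary is computed in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}
\subsection{Macdonald-Koornwinder polynomials \cite{koo}}
Let $\Lambda_n$ be the set of partitions $\lambda$ of length $\ell(\lambda)\leq n$, and let $\lambda'$ denote the conjugate partition. Throughout,
\begin{equation*}
0<q,t<1,\qquad \bt=(t_0,t_1,t_2,t_3)\in(-1,1)^4 .
\end{equation*}
With the usual $q$-Pochhammer symbols, put
\begin{equation}\label{theta}
\Theta(w;z_1,\ldots,z_n):=\frac{\prod_{l=0}^3(t_lw;q)_\infty}{(w^2;q)_\infty}\prod_{i=1}^n\frac{(twz_i,tw/z_i;q)_\infty}{(wz_i,w/z_i;q)_\infty}.
\end{equation}
The polynomials $P_\lambda(z)=P_\lambda(z_1,\ldots,z_n;q,t,\bt)$, $\lambda\in\Lambda_n$, are invariant under permutations and inversions of the variables. They are unitriangular in the symmetrized monomials $m_\lambda$ for the dominance order, and orthogonal on the unit torus for the density
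$\Delta_n=\prod_{i=1}^n|\Theta(z_i;z_1,\ldots,z_{i-1})|^{-2}$.
The norm of $L^2(\Delta_n)$ is written $\|\cdot\|_n$. The $P_\lambda$ are continuous in the parameters and symmetric in $t_0,\ldots,t_3$, and
\begin{equation}\label{flip}
P_\lambda(-z;q,t,-\bt)=(-1)^{|\lambda|}P_\lambda(z;q,t,\bt).
\end{equation}
Let $e:=t_0t_1t_2t_3$, and let $T_i$ replace $z_i$ by $qz_i$. Koornwinder's difference equation reads
\begin{equation}\label{diffeq}
\sum_{i=1}^n\sum_{\epsilon=\pm1}\frac{\Theta(z_i^\epsilon;(z_j)_{j\neq i})}{\Theta(qz_i^\epsilon;(z_j)_{j\neq i})}(T_i^\epsilon-1)P_\lambda=E_\lambda P_\lambda ,
\end{equation}
with $E_\lambda=\sum_i\bigl(t^{i-1}(q^{-\lambda_i}-1)+eq^{-1}t^{2n-i-1}(q^{\lambda_i}-1)\bigr)$.

\subsection{Pieri coefficients and branching polynomials \cite{die,sah,die-ems}}
Put $\langle x;z\rangle:=x+x^{-1}-z-z^{-1}$ and $\langle x;t_0\rangle_{t,k}:=\prod_{i=0}^{k-1}\langle x;t^it_0\rangle$. The dual parameters are given by $\hat t_0^2=e/q$ and $\hat t_0\hat t_l=t_0t_l$ ($l=1,2,3$). We abbreviate
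\begin{gather*}
A(y):=\frac{\prod_{l=0}^3(1-\hat t_ly)}{t_0(1-y^2)(1-qy^2)},\qquad
\chi(y,y'):=\frac{(1-tyy')(1-ty/y')}{t(1-yy')(1-y/y')}=\frac{\langle y';ty\rangle}{\langle y';y\rangle},\\
\zeta(w):=\frac{(1-tw)(1-qw/t)}{(1-w)(1-qw)},\qquad
\tilde\zeta(w):=\frac{(1-tw)(1-qtw)}{t(1-w)(1-qw)} .
\end{gather*}
Given variables $y_i$ ($i\in K$) and a map $\sigma:K\to\{-1,0,1\}$, let
\begin{equation*}
Z_\sigma:=\prod_{i<i',\ \sigma_i\sigma_{i'}\neq0}\zeta(y_i^{\sigma_i}y_{i'}^{\sigma_{i'}})\prod_{\sigma_i\neq0,\ \sigma_j=0}\chi(y_i^{\sigma_i},y_j).
\end{equation*}
For functions $\phi,\rho$ of one variable we set
\begin{equation*}
S_k[\phi,\rho]:=\sum_{\sigma\text{ with $k$ zeros}}Z_\sigma\prod_{\sigma_i\neq0}\phi(y_i^{\sigma_i})\prod_{\sigma_j=0}\rho(y_j).
\end{equation*}

Let $\kappa,\nu\in\Lambda_m$ be such that all $\epsilon_j:=\nu_j-\kappa_j$ lie in $\{-1,0,1\}$. Put
\begin{equation*}
J:=\{j\mid\epsilon_j\neq0\},\quad K:=\{j\mid\epsilon_j=0\},\quad Y_j:=t^{m-j}q^{\kappa_j},\quad y_j:=\hat t_0Y_j .
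\end{equation*}
The Pieri formulas of \cite[Sec.~2]{die-ems}, summed by means of the Cauchy identity \cite[Eq.~(4.3)]{die-ems}, become
\begin{equation}\label{pieri}
P_\kappa(z)\prod_{i=1}^m\langle x;z_i\rangle=\sum_\nu(-1)^{|J|}a_{\kappa\nu}\,U_{\kappa\nu}(x)\,P_\nu(z).
\end{equation}
The sum is over the $\nu$ just described, and
\begin{align}
U_{\kappa\nu}(x)&=\sum_{k=0}^{|K|}\langle x;t_0\rangle_{t,k}\,S_k[A,1],\label{U}\\
a_{\kappa\nu}&=\frac{P_\kappa(\tau)}{P_\nu(\tau)}\prod_{j\in J}A(y_j^{\epsilon_j})\prod_{\substack{j,j'\in J\\ j<j'}}\tilde\zeta(y_j^{\epsilon_j}y_{j'}^{\epsilon_{j'}})\prod_{j\in J,\ i\in K}\chi(y_j^{\epsilon_j},y_i).\label{a}
\end{align}
Here $\tau_j=t^{m-j}t_0$, $\hat\tau_j=t^{m-j}\hat t_0$ and
\begin{equation}\label{eval}
P_\kappa(\tau)=\prod_j\frac{\prod_l(\hat t_l\hat\tau_j;q)_{\kappa_j}}{\tau_j^{\kappa_j}(\hat\tau_j^2;q)_{2\kappa_j}}
\prod_{j<k}\frac{(t\hat\tau_j\hat\tau_k;q)_{\kappa_j+\kappa_k}(t^{k-j+1};q)_{\kappa_j-\kappa_k}}{(\hat\tau_j\hat\tau_k;q)_{\kappa_j+\kappa_k}(t^{k-j};q)_{\kappa_j-\kappa_k}} .
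\end{equation}
The function $U_{\kappa\nu}$ is a monic polynomial of degree $|K|$ in $x+x^{-1}$. By \eqref{pieri} it is therefore symmetric in $t_0,\ldots,t_3$, and by \eqref{flip}
\begin{equation}\label{Uflip}
U_{\kappa\nu}(-x;-\bt)=(-1)^{|K|}U_{\kappa\nu}(x;\bt).
\end{equation}

Write $\mu\preceq\lambda$ if $\lambda$ arises from $\mu$ by adding at most two horizontal strips. By \cite[Thm.~1]{die-ems}, one has for $n\geq0$ and $\lambda\in\Lambda_{n+1}$ that
\begin{gather}
P_\lambda(z_1,\ldots,z_n,x)=\sum_{\mu\in\Lambda_n,\ \mu\preceq\lambda}P_\mu(z_1,\ldots,z_n)P_{\lambda/\mu}(x),\nonumber\\
P_{\lambda/\mu}(x)=a_{\kappa\nu}U_{\kappa\nu}(x)\big|_{q\leftrightarrow t},\qquad\kappa=n^m-\mu',\quad\nu=(n+1)^m-\lambda'.\label{branch}
\end{gather}
Here $m\geq\lambda_1$, and $(n^m-\mu')_j=n-\mu'_{m+1-j}$. We put $P_{\lambda/\mu}:=0$ unless $\mu\preceq\lambda$. These polynomials depend on $n$, which is suppressed in the notation.

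\subsection{Macdonald polynomials \cite[Ch.~VI]{mac}, \cite{mat}}
The monic Macdonald polynomials and their skew versions are written $P^A_\lambda$ and $P^A_{\lambda/\mu}$. Their monomial coefficients are nonnegative. In $N$ variables the label may be any weakly decreasing element of $\mathbb Z^N$, via $P^A_{\lambda+1^N}=w_1\cdots w_NP^A_\lambda$.

Let $\langle f,g\rangle_N$ be the integral of $f(w)g(w^{-1})$ over the unit torus against the probability measure proportional to $\prod_{i\neq j}(w_i/w_j;q)_\infty/(tw_i/w_j;q)_\infty$. It is related to Macdonald's scalar product $\langle\cdot,\cdot\rangle$ on symmetric functions by
\begin{equation}\label{norm}
\langle P^A_\lambda,P^A_\mu\rangle_N=\langle P^A_\lambda,P^A_\mu\rangle\prod_{(i,j)\in\lambda}\frac{1-q^{j-1}t^{N-i+1}}{1-q^jt^{N-i}} .
\end{equation}

For a triple $\omega=(\alpha,\beta,\gamma)$ with $\alpha_1\geq\alpha_2\geq\cdots\geq0$, $\beta_1\geq\beta_2\geq\cdots\geq0$, $\gamma\geq0$ and $\sum_i(\alpha_i+\beta_i)<\infty$, let
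\begin{equation*}
\Pi_\omega(x):=\exp(\gamma x)\prod_{i\geq1}\frac{(t\alpha_ix;q)_\infty}{(\alpha_ix;q)_\infty}\,(1+\beta_ix).
\end{equation*}
Matveev's theorem states that a real specialization $\varrho$ of the symmetric functions is nonnegative on all $P^A_\lambda$ iff
\begin{equation}\label{matveev}
\exp\Bigl(\sum_{j\geq1}\frac{1-t^j}{1-q^j}\frac{p_j(\varrho)}{j}x^j\Bigr)=\Pi_\omega(x)\quad\text{for some }\omega .
\end{equation}

\section{Boundary of the branching graph}\label{sec3}
From now on it is assumed that the $t_l$ are neither all positive nor all negative. After a permutation this means that
\begin{equation}\label{sign}
t_1\leq0\leq t_0 .
\end{equation}
Fix a base point $0<x_0\leq1$. A \emph{coherent system} is a sequence of functions $h_n:\Lambda_n\to[0,\infty)$, $n\geq0$, with $h_0=1$ and
\begin{equation}\label{coherent}
h_n(\mu)=\sum_{\lambda\in\Lambda_{n+1}}h_{n+1}(\lambda)P_{\lambda/\mu}(x_0)\qquad(\mu\in\Lambda_n).
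\end{equation}
The \emph{boundary} is the set of extreme points of the convex set of coherent systems. Let $\Omega(x_0)$ consist of the triples $\omega$ with $\alpha_1<x_0$ and $\beta_1\leq1$, and put
\begin{equation*}
f_\omega(x):=\Pi_\omega(x)\,\Pi_\omega(x^{-1}).
\end{equation*}
Our main result is as follows; it is proven in Section \ref{sec5}.

\begin{theorem}[Boundary]\label{main}
For $\omega\in\Omega(x_0)$, the coefficients in the orthogonal expansions
\begin{equation}\label{expansion}
\prod_{i=1}^n\frac{f_\omega(z_i)}{f_\omega(x_0)}=\sum_{\lambda\in\Lambda_n}h_n^\omega(\lambda)\,P_\lambda(z_1,\ldots,z_n;q,t,\bt)
\end{equation}
form a coherent system, and $\omega\mapsto h^\omega$ is a bijection of $\Omega(x_0)$ onto the boundary. Every coherent system equals $\int h^\omega\,\pi(d\omega)$ for a unique Borel probability measure $\pi$ on $\Omega(x_0)$.
\end{theorem}

The proof also classifies the analogs of the totally positive sequences of \cite{edr}.

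\begin{corollary}[Positive Functions]\label{positive}
Let $f\not\equiv0$ be holomorphic near the unit circle with $f(x)=f(x^{-1})$. The Macdonald-Koornwinder coefficients of $f(z_1)\cdots f(z_n)$ are nonnegative for all $n$ iff $f$ is a positive multiple of $f_\omega$ for some $\omega\in\Omega(1)$.
\end{corollary}

The input from the branching formula is contained in the next statement, which is proven in Section \ref{sec4}.

\begin{theorem}[Branching Polynomials]\label{bounds}
There exist constants $C$ and $d_0$, depending only on $q,t,\bt$, such that the following holds for all $n\geq0$, $\lambda\in\Lambda_{n+1}$ and $\mu\in\Lambda_n$ with $\mu\preceq\lambda$.
\begin{itemize}
\item[(i)] $P_{\lambda/\mu}(x)>0$ for $x>0$.
\item[(ii)] $|P_{\lambda/\mu}(x)|\leq C\,P_{\lambda/\mu}(x_0)$ for $x_0\leq|x|\leq x_0^{-1}$.
\item[(iii)] If $n-\ell(\mu)\geq d_0$ and $|x|=1$, then
\begin{equation*}
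|P_{\lambda/\mu}(x)-P^A_{\lambda/\mu}(x,x^{-1})|\leq C\,t^{n-\ell(\mu)}P^A_{\lambda/\mu}(1,1).
\end{equation*}
\end{itemize}
\end{theorem}

By (i), the coherent systems correspond to the Gibbs measures on infinite chains $\lambda^{(0)}\preceq\lambda^{(1)}\preceq\cdots$ with $\lambda^{(n)}\in\Lambda_n$. The initial segment of length $n$ receives the probability $h_n(\lambda^{(n)})\prod_{i=1}^nP_{\lambda^{(i)}/\lambda^{(i-1)}}(x_0)$.

\begin{corollary}[Large Number of Variables]\label{limit}
Let $\omega\in\Omega(x_0)$. For almost every chain under the Gibbs measure of $h^\omega$, and for every $n$,
\begin{equation*}
\lim_{N\to\infty}\frac{P_{\lambda^{(N)}}(z_1,\ldots,z_n,x_0,\ldots,x_0)}{P_{\lambda^{(N)}}(x_0,\ldots,x_0)}=\prod_{i=1}^n\frac{f_\omega(z_i)}{f_\omega(x_0)}
\end{equation*}
uniformly for $x_0\leq|z_i|\leq x_0^{-1}$.
\end{corollary}

\begin{remark}
The parameter set of the boundary does not depend on $\bt$. For $t=q$, $\bt=(q^{1/2},-q^{1/2},q,-q)$ and $x_0=1$, the $P_\lambda$ are the symplectic characters and Theorem \ref{main} reduces to the classification of the characters of $Sp(\infty)$ in \cite{boy}.
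\end{remark}

\begin{remark}
Condition \eqref{sign} is what makes the terms in Section \ref{sec4} positive, both for $\bt$ and for $-\bt$. The case in which all four $t_l$ are positive, or all are negative, is left open. We also do not characterize all sequences $\lambda^{(N)}$ for which the ratios in Corollary \ref{limit} converge.
\end{remark}

\section{Proof of the bounds for the branching polynomials}\label{sec4}
We study $a=a_{\kappa\nu}$ and $U=U_{\kappa\nu}$, and interchange $q$ and $t$ at the end. All constants in this section, explicit or implied, depend only on $q,t,\bt$. Identities are derived for generic parameters and extended by continuity once they are written without vanishing denominators.

\subsection{Resummation}
Put $\xi_k:=xt^k$ and $v_k:=t_1/(q\hat t_0\xi_k)$, and define
\begin{gather*}
\phi_k(y):=A(y)\,\frac{\hat t_1(1-qv_ky)(1-qy/\hat t_1)}{qv_k(1-y/v_k)(1-\hat t_1y)},\qquad
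\rho_k(y):=\frac1{\hat t_0\langle y;v_{k-1}\rangle},\\
b_k:=\prod_{i=0}^{k-1}\xi_i^{-1}\Bigl(1-\frac{t_1}{q\xi_i}\Bigr)(1-t_0\xi_i)(1-t_2\xi_i)(1-t_3\xi_i).
\end{gather*}

\begin{lemma}\label{resum}
As rational functions of independent variables $y_i$, $i\in K$,
\begin{equation*}
\sum_k\langle x;t_0\rangle_{t,k}\,S_k[A,1]=\sum_kb_k\,S_k[\phi_k,\rho_k].
\end{equation*}
\end{lemma}

\begin{proof}
We use induction on $|K|$, the case $K=\emptyset$ being trivial. Regard both sides as functions of one of the variables, say $y_1$. Each $S_k$ is invariant under permutations and inversions of the variables, so the simple poles of its terms at $y_1=\pm1$ and $y_1=y_j^{\pm1}$ cancel. Up to this symmetry, the remaining poles are simple and lie at $qy_1y_2=1$, at $qy_1^2=1$ and (on the right only) at $y_1=v_k$.

The quotient $g=\phi_k/A$ satisfies $g(y)g(1/(qy))=1$ and $g(\pm q^{-1/2})=1$. At $qy_1y_2=1$ only the terms with $\sigma_1=\sigma_2=1$ contribute, and there
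\begin{equation*}
\zeta(y_1y^{\pm1})\zeta(y_2y^{\pm1})=\chi(y_1,y)\chi(y_2,y)=\zeta(y_1y)\zeta(y_1/y).
\end{equation*}
Hence on both sides the residue is one and the same factor times the corresponding sum for $K\setminus\{1,2\}$. At $qy_1^2=1$ only $\sigma_1=1$ contributes, and $\zeta(y_1y^{\pm1})=\chi(y_1,y)$. Here the residue is a common factor times the sum for $K\setminus\{1\}$. By induction these residues agree.

The pole at $y_1=v:=v_k$ occurs in $S_k$ for $\sigma_1=1$ and in $S_{k+1}$ for $\sigma_1=0$. Since $v_{k+1}=v/t$ and $v_{k-1}=tv$, one has
\begin{equation*}
\phi_k(y)\zeta(vy)=\phi_{k+1}(y)\chi(y,v),\qquad\rho_k(y)\chi(v,y)=\rho_{k+1}(y).
\end{equation*}
The two residues are thus the same sum multiplied by, respectively,
\begin{equation*}
b_k\operatorname*{Res}_{y=v}\phi_k=-\frac{b_kv\xi_k}{1-v^2}\Bigl(1-\frac{t_1}{q\xi_k}\Bigr)\prod_{l=0,2,3}\Bigl(1-\frac1{t_l\xi_k}\Bigr)
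\end{equation*}
and $b_{k+1}\operatorname{Res}_{y=v}\rho_{k+1}=-b_{k+1}v^2/(\hat t_0(1-v^2))$. These cancel by the definition of $b_k$.

Finally, as $y_1\to0$,
\begin{equation*}
S_k[\phi,\rho]\to\bigl(\phi(0)t^{-k}+\phi(\infty)t^k\bigr)S_k'[\phi,\rho]+\rho(0)S'_{k-1}[\phi,\rho],
\end{equation*}
where the prime refers to $K\setminus\{1\}$. We have $A(0)^{-1}=A(\infty)=t_0$, $\phi_k(0)=\phi_k(\infty)^{-1}=\xi_k$ and $\rho_k(0)=0$. Each side therefore tends to $x+x^{-1}$ times the same side for $K\setminus\{1\}$. The difference has no poles and vanishes at $0$ and $\infty$, so it is zero.
\end{proof}

For $y=\hat t_0Y$ and $p:=t_0t_2t_3$, the new factors take the form
\begin{align*}
\phi_k(y)&=\frac{\xi_k-t_1Y}{1-p\xi_kY}\cdot\frac{(1-eY/q)(1-t_0t_2Y)(1-t_0t_3Y)(1-t_2t_3Y)}{(1-eY^2/q)(1-eY^2)},\\
\phi_k(y^{-1})&=\frac{1-p\xi_kY/q}{\xi_k-t_1Y/q}\cdot\frac{(1-Y)\prod_{l=0,2,3}(1-t_1t_lY/q)}{(1-eY^2/q)(1-eY^2/q^2)},\\
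\rho_k(y)&=\frac{Y}{(1-t_1Y/(q\xi_{k-1}))(1-p\xi_{k-1}Y)} .
\end{align*}

\subsection{Signs}
We return to $Y_j=t^{m-j}q^{\kappa_j}$ and write $\theta_{ij}:=(1-tY_i/Y_j)/(1-Y_i/Y_j)$. Call a factor $(1-c)^{\pm1}$ \emph{regular} if $c$ is a product of one or more of the $t_l$ and a number of modulus at most $1$. Notice that $Y_j\leq q$ if $\kappa_j>0$, and that $Y_iY_j\leq tq^{\kappa_i+\kappa_j}$ for $i\neq j$. Irregular factors will be removed by the telescoping identity
\begin{equation}\label{telescope}
\frac{1-\hat t_0\hat\tau_j}{1-\hat\tau_j^2}\prod_{i>j}\frac{1-t\hat\tau_j\hat\tau_i}{1-\hat\tau_j\hat\tau_i}=1 .
\end{equation}

We first check that $a>0$. One has
\begin{equation*}
A(y_j^{-1})=t_0\,\frac{(1-Y_j)\prod_{1\leq l<l'\leq3}(1-t_lt_{l'}Y_j/q)}{(1-eY_j^2/q)(1-eY_j^2/q^2)},
\end{equation*}
and the powers of $t_0$ in \eqref{a} cancel. The other $\bt$-dependent factors in \eqref{a} and \eqref{eval} are regular, apart from groups of the form \eqref{telescope}. Such a group occurs in \eqref{eval} for each nonzero part, and in the products of \eqref{a} for each $j\in J$ with $\kappa_j=0$. The remaining factors of \eqref{eval} are positive, and so is $1-Y_j$ when $\epsilon_j=-1$. Up to powers of $t$, we are left with factors $\theta_{ij}$ and $\tilde\zeta(Y_i/Y_j)$. As $\nu$ is a partition, $Y_i/Y_j$ is either at most $t$, or else at least $1/(qt)$ in the first case and at least $1/(q^2t)$ in the second. Hence $a>0$.

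By Lemma \ref{resum}, $U(x)=\sum_\sigma T_\sigma(x)$, where $T_\sigma$ is the term of $b_kS_k[\phi_k,\rho_k]$ labelled by $\sigma$ and $k$ is the number of zeros of $\sigma$. Call $\sigma$ \emph{admissible} if
\begin{equation*}
\sigma_i\geq\sigma_j\ \text{ whenever }i<j\text{ and }\kappa_i=\kappa_j,\qquad\sigma_i\geq0\ \text{ whenever }\kappa_i=0 .
\end{equation*}
The indices in $K$ with a given value of $\kappa_i$ form an interval, which ends at $m$ if this value is $0$. If $\kappa_i=\kappa_{i+1}$ and $\sigma_i<\sigma_{i+1}$, then $Z_\sigma$ contains the factor $1-tY_{i+1}/Y_i=0$. If $\kappa_m=0$ and $\sigma_m=-1$, then $T_\sigma$ contains the factor $1-Y_m=0$. So only admissible $\sigma$ contribute.

For admissible $\sigma$ we write $T_\sigma=T^\flat_\sigma R_\sigma$, where $T_\sigma^\flat$ is the value of $T_\sigma$ at $t_0=t_2=t_3=0$:
\begin{multline}\label{flat}
T^\flat_\sigma(x)=Z^\flat_\sigma\prod_{\sigma_i=1}(\xi_k-t_1Y_i)\prod_{\sigma_i=-1}\frac{1-Y_i}{\xi_k-t_1Y_i/q}\\
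\times\prod_{\sigma_j=0}\frac{Y_j}{1-t_1Y_j/(q\xi_{k-1})}\prod_{i=0}^{k-1}\frac{1-t_1/(q\xi_i)}{\xi_i},
\end{multline}
\begin{equation*}
Z^\flat_\sigma=\prod_{\sigma_i=1,\ \sigma_j=-1}\zeta(Y_i/Y_j)\prod_{\sigma_i=1,\ \sigma_j=0}t^{-1}\theta_{ij}\prod_{\sigma_i=-1,\ \sigma_j=0}\theta_{ji}.
\end{equation*}
By admissibility, all ratios occurring in $Z^\flat_\sigma$ (namely $Y_i/Y_j$ in the first two products and $Y_j/Y_i$ in the third) lie in
\begin{equation}\label{range}
(0,t]\cup[1/(qt),\infty).
\end{equation}
Thus $Z^\flat_\sigma>0$, and $T_\sigma^\flat(x)>0$ if $t_1\leq0<x$.

Let $|x|\leq1$. The quotient $R_\sigma$ consists of regular factors, together with one group \eqref{telescope} for each $j$ with $\sigma_j=1$ and $\kappa_j=0$. Since $Y_i\leq t^{m-i}$ and $|\xi_i|\leq t^i$, the sum of the $|c|$ over the regular factors is bounded. Consequently,
\begin{equation}\label{R}
C^{-1}\leq|R_\sigma(x)|\leq C,\qquad R_\sigma(x)>0\ \text{ for }0<x\leq1 .
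\end{equation}
This holds regardless of the signs of $t_0,t_2,t_3$. There is always an admissible $\sigma$, namely $\sigma\equiv1$. Hence
\begin{equation}\label{Upos}
U(x;\bt)>0\quad\text{for $x>0$ whenever some $t_l\leq0$,}
\end{equation}
and part (i) of Theorem \ref{bounds} follows from \eqref{branch}.

\subsection{Uniform bound}
Let $U^0(x):=U(x;0,0,0,0)$. By \eqref{flat} this Laurent polynomial has nonnegative coefficients. It is invariant under $x\to x^{-1}$, so it is nonincreasing on $(0,1]$. Apply \eqref{R} twice, using the symmetry in the parameters in between. For $t_1\leq0$ and $0<r\leq1$ this gives
\begin{equation}\label{compare}
U(r;\bt)\asymp U(r;0,t_1,0,0)=U(r;t_1,0,0,0)\asymp U^0(r),
\end{equation}
where $\asymp$ means that the ratio is bounded above and below by positive constants.

Now let $\operatorname{Re}x\geq0$ and $0<|x|\leq1$. In \eqref{flat}, $x$ enters through a monomial and through factors $(x+c)^{\pm1}$ with $c\geq0$. For $c>0$,
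\begin{equation*}
1\leq\frac{|x|+c}{|x+c|}\leq1+\min(c/|x|,|x|/c).
\end{equation*}
If $t_1<0$, the $c$ in the denominator form two families, each proportional to a set of distinct $Y_i$. Consecutive members of a family thus have a ratio of at most $t$. It follows that
\begin{equation}\label{arc}
|T_\sigma(x)|\leq C\,T^\flat_\sigma(|x|).
\end{equation}
By \eqref{compare} we obtain $|U(x)|\leq CU^0(|x|)$. For $\operatorname{Re}x\leq0$ the same bound follows from \eqref{Uflip}, because $(-t_1,-t_0,-t_2,-t_3)$ again satisfies \eqref{sign}. For $x_0\leq|x|\leq1$ we conclude that $|U(x)|\leq CU^0(x_0)\leq C'U(x_0)$. This proves part (ii).

\subsection{Comparison with the Macdonald polynomials}
Let $d:=\kappa_m$ be large, so that $Y_j\leq q^dt^{m-j}$. Define
\begin{equation*}
U^A(x):=\sum_\sigma x^{\sum_i\sigma_i}Z^\flat_\sigma ,
\end{equation*}
with the sum over the admissible $\sigma$ without zeros. For such $\sigma$ and $|x|=1$ one has $T_\sigma(x)=x^{\sum\sigma_i}Z^\flat_\sigma(1+O(q^d))$. Let $U^*(\bt)$ be the sum of the $T_\sigma(1)$ over the admissible $\sigma$ with at least one zero. We claim that
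\begin{equation}\label{star}
U^*(\bt)=O(q^d)\,U^A(1).
\end{equation}
By \eqref{R}, $U^*(\bt)\leq CU^*(0,t_1,0,0)$ and $U^*(t_1,0,0,0)\leq CU^*(0,0,0,0)$. By the equality in \eqref{compare}, $U^*(0,t_1,0,0)$ and $U^*(t_1,0,0,0)$ differ by $O(q^d)U^A(1)$. It thus suffices to treat $\bt=0$, where
\begin{equation*}
T_\sigma(1)\leq Z^\flat_\sigma\;t^{k\sum_i\sigma_i-\binom k2}\prod_{\sigma_j=0}Y_j .
\end{equation*}

Let $\bar\sigma$ arise from $\sigma$ by changing every $0$ into $-1$; it is again admissible. Fix a zero $j$ of $\sigma$ and attach to it the factors $\theta_{ij}$ (for $\sigma_i=1$), $t^{-1}\theta_{ji}$ (for $\sigma_i=-1$), $t^{-1}$ (for $\sigma_i=0$, $i>j$) and $Y_j$. Over all zeros $j$, this accounts for the entire right-hand side except for the $\zeta$-factors of $Z^\flat_\sigma$.

In view of \eqref{range}, an index $i<j$ contributes at most $1+O(t^{j-i})$, and an index $i>j$ at most $t^{-1}(1+O(t^{i-j}))$. The product attached to $j$ is therefore at most $Ct^{-(m-j)}Y_j=Cq^{\kappa_j}$. The factors $\zeta(Y_i/Y_j)$, $\sigma_i=1$, that $j$ adds to $Z^\flat_{\bar\sigma}$ have a product bounded away from zero, again by \eqref{range}. Hence
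\begin{equation*}
T_\sigma(1)\leq Z^\flat_{\bar\sigma}\prod_{\sigma_j=0}Cq^{\kappa_j}.
\end{equation*}
Given $\bar\sigma$, an admissible $\sigma$ is determined by the number of its zeros at each value of $\kappa_j$. So $U^*(0,0,0,0)\leq U^A(1)\bigl(\prod_{s\geq d}(1-Cq^s)^{-1}-1\bigr)$, which proves \eqref{star}.

Combining \eqref{star} with \eqref{arc} and \eqref{R}, and using \eqref{Uflip} for $\operatorname{Re}x\leq0$, we find that
\begin{equation}\label{UA}
U(x)=U^A(x)+O(q^d)\,U^A(1)\qquad(|x|=1).
\end{equation}
Next let $J_\pm:=\{j\mid\epsilon_j=\pm1\}$ and $\delta:=(1,t,\ldots,t^{m-1})$. Up to a factor $1+O(q^d)$, formulas \eqref{a} and \eqref{eval} give $a=a^A$, where
\begin{multline*}
a^A:=\frac{P^A_\kappa(\delta)}{P^A_\nu(\delta)}\;t^{\binom{|J_+|}2+\binom{|J_-|}2-(m-1)|J_-|}\\
\times\prod_{j\in J_+,\,j'\in J_-}t\tilde\zeta(Y_j/Y_{j'})\prod_{j\in J_+,\,i\in K}\theta_{ji}\prod_{j\in J_-,\,i\in K}\theta_{ij}.
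\end{multline*}

We now identify $a^AU^A(x)$. For $\bar P_\kappa:=P^A_\kappa/P_\kappa^A(\delta)$ and the elementary symmetric polynomials $e_r$, Macdonald's Pieri rule \cite[Ch.~VI.6]{mac} reads
\begin{align*}
e_r(z)\bar P_\kappa&=t^{\binom r2}\sum_{|I|=r}\bar P_{\kappa+1_I}\prod_{i\in I,\,j\notin I}\theta_{ij},\\
e_r(z^{-1})\bar P_\kappa&=t^{\binom r2-r(m-1)}\sum_{|I|=r}\bar P_{\kappa-1_I}\prod_{i\in I,\,j\notin I}\theta_{ji}.
\end{align*}
Multiply $P^A_\kappa$ by
\begin{equation*}
\prod_i(x+x^{-1}+z_i+z_i^{-1})=\sum_{r,r'}x^{r+r'-m}e_{r'}(z^{-1})e_r(z).
\end{equation*}
One reaches $\nu$ by raising the parts in $J_+\cup I$ and then lowering those in $J_-\cup I$, for some $I\subset K$. A pair $i\in I$, $j\in K\setminus I$ contributes $t\zeta(Y_i/Y_j)$ in these two steps, and the other pairs give the products in $a^A$. The powers of $t$ that depend on $|I|$ cancel, since $|J|+|K|=m$. The total contribution of $I$ is $a^A$ times the term of $U^A(x)$ with $\sigma=1$ on $I$ and $\sigma=-1$ on $K\setminus I$.

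So $a^AU^A(x)$ is the coefficient of $P^A_\nu$ in the above product. After $q\leftrightarrow t$ and the substitution in \eqref{branch}, this coefficient equals $P^A_{\lambda/\mu}(x,x^{-1})$, by the dual Cauchy identity \cite[Ch.~VI, (5.4)]{mac}. As $\kappa_m=n-\ell(\mu)$, part (iii) follows from \eqref{UA}. \qed

\section{Proof of the boundary theorem}\label{sec5}
\subsection{Construction of the coherent systems}
Let $\lambda\in\Lambda_{n+1}$ and let $z$ lie on the $n$-dimensional torus. The function $w^{\lambda_1}P_\lambda(z,w)/\Theta(w;z)$ is holomorphic in $w$ on the closed unit disc. Its squared norm in the Hardy space with values in $L^2(\Delta_n)$ equals $\|P_\lambda\|^2_{n+1}$. Hence
\begin{equation}\label{hardy}
\|P_\lambda(\cdot,w)\|_n\leq C_{n,w}\,|w|^{-\lambda_1}\|P_\lambda\|_{n+1}\qquad(0<|w|<1),
\end{equation}
with $C_{n,w}$ locally bounded on the open disc.

\begin{lemma}\label{exist}
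For $\omega\in\Omega(1)$, the Macdonald-Koornwinder coefficients of $\prod_{i=1}^nf_\omega(z_i)$ are nonnegative.
\end{lemma}

\begin{proof}
On the unit circle $f_\omega$ is a uniform limit of finite products of the functions
\begin{equation*}
(1+\beta x)(1+\beta/x)\quad(\beta>0),\qquad\frac{(t\alpha x,t\alpha/x;q)_\infty}{(\alpha x,\alpha/x;q)_\infty}\quad(0<\alpha<1).
\end{equation*}
It thus suffices to show that $P_\mu(z)\prod_if(z_i)$ has nonnegative coefficients when $f$ is one of these. In the first case the coefficients are $\beta^na_{\mu\nu}U_{\mu\nu}(\beta;-\bt)$, by \eqref{pieri} and \eqref{Uflip}. They are positive by \eqref{Upos}, since $-t_0\leq0$.

For the second case put $\Psi_L(z,w):=w^LP_{(L,\mu)}(z,w)$ with $L\geq\mu_1$. This is a polynomial in $w$, and $\Psi_L(z,0)=P_\mu(z)$ by \eqref{branch}. The norms $\|P_\lambda\|_{n+1}\leq\|m_\lambda\|_{n+1}$ are bounded. By \eqref{hardy}, the $\Psi_L$ are therefore locally bounded on the unit disc, uniformly in $L$, as functions with values in $L^2(\Delta_n)$. Their $k$th Taylor coefficients lie in the finite-dimensional space of Laurent polynomials in $z$ of total degree at most $|\mu|+k$.

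Multiply \eqref{diffeq} for $P_{(L,\mu)}$ by $q^Lw^L$ and expand around $w=0$. Since $q^LE_{(L,\mu)}\to1$, any coefficientwise limit point $\Psi$ of the $\Psi_L$ satisfies
\begin{equation*}
\frac{\Theta(w;z)}{\Theta(qw;z)}\Psi(z,qw)=\Psi(z,w),\qquad\Psi(z,0)=P_\mu(z).
\end{equation*}
The only solution is $\Psi=\Theta(w;z)P_\mu(z)$. It follows that in $L^2(\Delta_n)$
\begin{equation*}
\Theta(\alpha;z)P_\mu(z)=\lim_{L\to\infty}\sum_\nu\alpha^LP_{(L,\mu)/\nu}(\alpha)P_\nu(z).
\end{equation*}
The claim now follows from Theorem \ref{bounds}(i) and \eqref{theta}.
\end{proof}

\begin{lemma}\label{analytic}
Let $f(x)=f(x^{-1})$ be holomorphic for $r_0<|x|<r_0^{-1}$, and let $h_n(\lambda)$ be the coefficient of $P_\lambda$ in $\prod_{i=1}^nf(z_i)$. Then
\begin{equation}\label{eigen}
\sum_{\lambda\in\Lambda_{n+1}}h_{n+1}(\lambda)P_{\lambda/\mu}(x)=f(x)\,h_n(\mu)\qquad(n\geq0,\ \mu\in\Lambda_n)
\end{equation}
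throughout this annulus.
\end{lemma}

\begin{proof}
The polynomial $P_\lambda$ is orthogonal to all symmetric Laurent polynomials of degree less than $\lambda_1$ in each variable. Truncating the Laurent series of $f$ gives $|h_{n+1}(\lambda)|\,\|P_\lambda\|_{n+1}=O(r^{\lambda_1})$ for every $r>r_0$. By \eqref{hardy}, the symmetry $w\to w^{-1}$ and the maximum principle, $\sum_\lambda h_{n+1}(\lambda)P_\lambda(\cdot,w)$ converges in $L^2(\Delta_n)$, locally uniformly on the annulus. The sum equals $f(w)\prod_{i=1}^nf(z_i)$ for $|w|=1$, and hence for all $w$. Now take the coefficient of $P_\mu$.
\end{proof}

By these two lemmas, $h^\omega$ is a coherent system for $\omega\in\Omega(x_0)$.

\subsection{Multiplicativity}
\begin{lemma}\label{ring}
Let $h$ be an extreme coherent system. Then \eqref{eigen} holds for $x_0\leq|x|\leq x_0^{-1}$, with a function $f$ that is continuous on this set and holomorphic in its interior. Moreover, $\sum_\lambda h_n(\lambda)P_\lambda(z)=\prod_if(z_i)$, with uniform convergence for $x_0\leq|z_i|\leq x_0^{-1}$.
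\end{lemma}

\begin{proof}
Fix $x$ and let $g_n(\mu)$ be the left-hand side of \eqref{eigen}. By Theorem \ref{bounds}(ii), the series converges absolutely and $|g_n|\leq Ch_n$. The symmetry of $P_\lambda$ in its last two variables gives
\begin{equation*}
\sum_\nu P_{\lambda/\nu}(x)P_{\nu/\mu}(x_0)=\sum_\nu P_{\lambda/\nu}(x_0)P_{\nu/\mu}(x),
\end{equation*}
so $g$ satisfies \eqref{coherent}. Hence $Ch\pm\operatorname{Re}g$ and $Ch\pm\operatorname{Im}g$ are nonnegative solutions of \eqref{coherent}. By extremality they are multiples of $h$, i.e.\ $g=f(x)h$ with $f(x)=g_0$. The other assertions follow by iteration, because $|P_\lambda(z)|\leq C^nP_\lambda(x_0,\ldots,x_0)$ and $\sum_\lambda h_n(\lambda)P_\lambda(x_0,\ldots,x_0)=1$.
\end{proof}

\subsection{Reduction to the Macdonald polynomials}
We need the following two-sided version of Matveev's theorem.

\begin{lemma}\label{twosided}
Let $g(w)=\sum_{k\in\mathbb Z}g_kw^k$ with $g_k\geq0$ and $g(1)=1$. Assume that
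\begin{itemize}
\item[(a)] $\langle g(w_1)\cdots g(w_N),P^A_\mu\rangle_N\geq0$ for all $N$ and all weakly decreasing $\mu\in\mathbb Z^N$;
\item[(b)] for some constant $C$, one has $g_{k'}g_{l'}\leq Cg_kg_l$ whenever $k+l=k'+l'$ and $|k-l|\leq|k'-l'|$.
\end{itemize}
Then $g(w)=c\,w^j\,\Pi_{\omega^+}(w)\Pi_{\omega^-}(w^{-1})$ with $c>0$, $j\in\mathbb Z$ and $\alpha_1^\pm<1$.
\end{lemma}

\begin{proof}
Both hypotheses are preserved if $g$ is multiplied by a power of $w$, so we may assume that $g_0>0$. By (b), $g_{k+l}\leq(Cg_l/g_0)g_k$ when $k$ and $l$ have the same sign. Since $g_l\to0$ as $l\to\pm\infty$, the coefficients decay exponentially. Thus $g$ is holomorphic in an annulus around the unit circle.

Pick a circle $|w|=r$ in this annulus on which $g$ has no zeros. By homogeneity, $g(rw)$ also satisfies (a). We have
\begin{equation*}
g(rw)=c\,w^jg_+(w)g_-(w^{-1}),\qquad g_\pm(w)=\exp\sum_{k\geq1}c_k^\pm w^k,
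\end{equation*}
with $c>0$ and exponentially decaying real $c_k^\pm$. Let $\varrho_\pm$ be the specializations for which the left-hand side of \eqref{matveev} equals $g_\pm$, and put $G_\pm:=\exp\sum_kc^\pm_kp_k$. By (a), one has $\langle G_+,P^A_\mu G_-\rangle_N\geq0$ for every partition $\mu$.

Both $G_+$ and $P^A_\mu G_-$ have finite norm for $\langle\cdot,\cdot\rangle$, as the $c_k^\pm$ decay exponentially. The product in \eqref{norm} is bounded by $\prod_{i\geq0,j\geq1}(1-q^jt^i)^{-1}$, and it tends to $1$ as $N\to\infty$. By dominated convergence,
\begin{equation*}
0\leq\langle G_+,P^A_\mu G_-\rangle=P^A_\mu(\varrho_+)\,G_-(\varrho_+).
\end{equation*}
Here $G_-(\varrho_+)$ is the exponential of a real number. So $\varrho_+$ is nonnegative on all $P^A_\mu$, and the same holds for $\varrho_-$ by the symmetry $w\to w^{-1}$. Matveev's theorem and a rescaling give the asserted form of $g$.

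If $\alpha_1^+>0$, then $1/\alpha_1^+>r$ is a pole of this product, since the positive zeros of $\Pi_{\omega^-}(w^{-1})$ are smaller than $r$. This pole lies outside the annulus, so $\alpha_1^+<1$. In the same way $\alpha_1^-<1$.
\end{proof}

\begin{lemma}\label{reduce}
Let $h_n\geq0$ with $h_0=1$ satisfy \eqref{eigen} for $|x|=1$, where $f$ is continuous and $f(1)>0$. Then $f$ is a positive multiple of $f_\omega$ for some $\omega\in\Omega(1)$.
\end{lemma}

\begin{proof}
Replacing $h_n$ by $h_n/f(1)^n$, we may assume that $f(1)=1$. For each $N$ some $h_N(\lambda)$ is positive. Deleting the first two parts of $\lambda$ gives a partition $\mu\preceq\lambda$, and $h_{N-1}(\mu)>0$ by \eqref{eigen} at $x=1$. Repeating this step shows that $h_n(\emptyset)>0$ for all $n$.

For large $n$ put $s:=\lfloor n/3\rfloor$ and
\begin{equation*}
G_n(w_1,\ldots,w_{2s}):=\sum_{\ell(\lambda)\leq2s}\frac{h_{n+s}(\lambda)}{h_n(\emptyset)}P^A_\lambda(w_1,\ldots,w_{2s}).
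\end{equation*}
Iterating \eqref{eigen} gives, for $|x_i|=1$,
\begin{equation*}
\prod_{i=1}^sf(x_i)=\sum_{\emptyset=\mu^{(0)}\preceq\cdots\preceq\mu^{(s)}}\frac{h_{n+s}(\mu^{(s)})}{h_n(\emptyset)}\prod_{i=1}^sP_{\mu^{(i)}/\mu^{(i-1)}}(x_i).
\end{equation*}
Here $\mu^{(i)}\in\Lambda_{n+i}$ has length at most $2i$. So Theorem \ref{bounds}(iii) applies to each factor, with an error constant $Ct^{n-s}$, and $st^{n-s}\to0$. Hence $G_n(1,\ldots,1)\to1$ and
\begin{equation}\label{approx}
G_n(x_1,x_1^{-1},\ldots,x_s,x_s^{-1})-\prod_{i=1}^sf(x_i)\to0
\end{equation}
uniformly as $n\to\infty$.

The quotient $G_n/G_n(1,\ldots,1)$ is the generating function of an exchangeable random vector $(X_1,\ldots,X_{2s})$ of integers. By \eqref{approx}, the characteristic function of $X_1-X_2$ converges to the continuous function $f$. So the differences $X_i':=X_i-X_{2s}$ are tight. Along a subsequence they converge in law to an infinite exchangeable sequence $(X_1',X_2',\ldots)$. By de Finetti's theorem, this sequence is independent and identically distributed given a random generating function $g(w)=\sum g_kw^k$, which is measurable with respect to its tail.

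For finite $n$, condition on $X_{N+1},\ldots,X_{2s}$. The skew Macdonald polynomials have nonnegative coefficients. So the conditional generating function of $(X_1',\ldots,X_N')$ is a nonnegative combination of Laurent polynomials $P^A_\mu(w_1,\ldots,w_N)$. Its scalar product with any $P^A_\mu$ is therefore nonnegative.

For $N=2$ and $D=\mu_1-\mu_2$, the nonzero coefficients of $P^A_\mu$ are
\begin{equation*}
\frac{(t;q)_j(t;q)_{D-j}(q;q)_D}{(q;q)_j(q;q)_{D-j}(t;q)_D}\qquad(0\leq j\leq D),
\end{equation*}
and these lie between two positive constants. Hence the conditional probability of $(k',l')$ is at most $C$ times that of $(k,l)$, under the conditions of Lemma \ref{twosided}(b).

Each of these countably many inequalities says that a bounded function of $(X_1',\ldots,X_N')$ has a nonnegative conditional expectation. They hold in particular when we condition on finitely many later $X_i'$. In this form they pass to the limit, and by martingale convergence they remain valid when we condition on all later $X'_i$. So $g$ satisfies (a) and (b) almost surely.

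Finally, \eqref{approx} shows that $\mathbb E|g(x)|^2=f(x)$ and $\mathbb E|g(x)|^4=f(x)^2$ for $|x|=1$. Thus $|g(x)|^2$ has variance zero, and by continuity $f(x)=g(x)g(x^{-1})$ on the circle almost surely. By Lemma \ref{twosided}, $f$ is a positive multiple of $f_\omega$, where $\omega$ is the union of $\omega^+$ and $\omega^-$ (with $\gamma=\gamma^++\gamma^-$). Replacing the finitely many $\beta_i>1$ by $\beta_i^{-1}$ only changes the constant.
\end{proof}

\subsection{Conclusion}
Let $h$ be extreme and take $f$ from Lemma \ref{ring}. We have $f(x_0)=1$, and $f(1)=\sum_kh_1(k)P_k(1)>0$ by Theorem \ref{bounds}(i). Lemma \ref{reduce} shows that $f$ is proportional to some $f_\omega$ with $\omega\in\Omega(1)$. If $\alpha_1>0$ then $f_\omega$ has a pole at $\alpha_1$, whereas $f$ is bounded for $x_0\leq|x|\leq1$. So $\alpha_1<x_0$. By orthogonality and the last assertion of Lemma \ref{ring}, $h=h^\omega$.

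The map $\omega\mapsto h^\omega$ is injective. Indeed, $h^\omega_1$ determines $f_\omega$ up to a constant. The $\alpha_i$ are recovered successively as the largest remaining pole in $(0,1)$, the $\beta_i$ from the negative zeros, and $\gamma$ from what is left.

In any branching graph, every coherent system is the barycenter of a unique probability measure on the extreme ones \cite[Thm.~9.2]{ols:unitary}. Let $\pi$ be this measure for $h^\omega$, transported to $\Omega(x_0)$ by the injective Borel map above. Expansion \eqref{expansion} for $n=1,2$ gives, for $|x|=1$,
\begin{equation*}
\Bigl(\frac{f_\omega(x)}{f_\omega(x_0)}\Bigr)^n=\int\Bigl(\frac{f_{\omega'}(x)}{f_{\omega'}(x_0)}\Bigr)^n\pi(d\omega').
\end{equation*}
These functions are real on the circle, so the variance vanishes and $\pi$ is concentrated at $\omega$. Hence every $h^\omega$ is extreme, and Theorem \ref{main} follows.

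In Corollary \ref{positive}, sufficiency is Lemma \ref{exist}. For necessity, Lemma \ref{analytic} gives \eqref{eigen} on the unit circle with $f(1)=\sum_kh_1(k)P_k(1)>0$, so that Lemma \ref{reduce} applies.

For Corollary \ref{limit}, observe that the ratio on the left is the conditional expectation of $P_{\lambda^{(n)}}(z)/P_{\lambda^{(n)}}(x_0,\ldots,x_0)$ given $\lambda^{(N)}$. This quotient is bounded by $C^n$. An extreme Gibbs measure has a trivial tail. By backward martingale convergence, the conditional law of $\lambda^{(n)}$ thus converges almost surely to its unconditional law, pointwise and hence in total variation. The limit is then evaluated by Lemma \ref{ring}. \qed

\end{document}
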